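\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pt}{\mathfrak{Pt}}
\newcommand{\g}{\mathsf g}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\bch}{bch}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Cyl}{Cyl}

\begin{document}
\title{Finite type invariants of arbitrary 3-manifolds and fatgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
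We define an invariant $\nabla(M)$ of compact connected oriented $3$-manifolds with parametrized boundary, with no hypothesis on their homology. It is the Kontsevich integral of a surgery presentation, taken modulo total derivatives. We prove that $\nabla$ is a universal rational finite type invariant in the sense of Goussarov and Habiro for every $M$, and this determines all the graded quotients of their filtration. We also prove that $\nabla$ is multiplicative, up to the usual signature anomaly, under composition of arbitrary connected cobordisms. Consequently the Ptolemy groupoid formula of Andersen, Bene, Meilhan and Penner extends from the Torelli group and integral homology spheres to all mapping classes and all $3$-manifolds. As an application of universality, no rational finite type invariant distinguishes $S^1\times S^2$ from its connected sum with an integral homology sphere.
\end{abstract}
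\maketitle

\section{Introduction}

In \cite{Go,Habiro}, Goussarov and Habiro attached to every compact oriented $3$-manifold $M$ a filtration $\F_0\supset\F_1\supset\cdots$ of the vector space spanned by the manifolds obtained from $M$ by surgery along Y-graphs (see \S\ref{sec:fti}). Finite type invariants are the linear forms that vanish on some $\F_k$. For rational homology spheres they all factor through the LMO invariant \cite{LMO}, or equivalently through the \AA rhus integral \cite{BGRT}; see \cite{Le,BGRT,Ga}. On the other hand, the LMO invariant is trivial once the first Betti number exceeds three; see \cite{HT}.

In \cite{ABMP}, Andersen, Bene, Meilhan and Penner used a fatgraph spine of a bordered surface to build a universal invariant of homology cylinders. Their main result \cite[Theorem 5.4]{ABMP} concerns an integral homology sphere reglued along a Heegaard surface by an element of the Torelli group. It computes the LMO invariant of the result from a product over Whitehead moves. They end by proposing the construction of universal perturbative invariants and TQFTs for general $3$-manifolds.

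The other functorial forms of the LMO invariant have similar limits. Those of Cheptea--Le \cite{CL} and Cheptea--Habiro--Massuyeau \cite{CHM}, and the extensions in \cite{Ma2,No}, require a Lagrangian condition on the cobordisms. This excludes most mapping classes and all closed manifolds with $b_1>0$. The gluing formulas of Murakami and Ohtsuki \cite{MO} allow any homology, but on closed manifolds they return the LMO invariant. For general $M$, Garoufalidis \cite{Ga} bounded $\F_k/\F_{k+1}$ from above by a space of Jacobi diagrams modulo his \emph{brane relations}, and he left lower bounds open for $b_1>0$. To our knowledge this has remained the state of the problem.

Here we remove the homological hypotheses. For every compact connected oriented $M$ we define a graded space $\A(M)$ of Jacobi diagrams (see \S\ref{sec:AM}) and an invariant $\nabla(M)\in\A(M)$ (see Theorem \ref{thm:inv}). We show (see Theorem \ref{thm:univ}) that $\nabla$ is universal, so that for manifolds with marked first homology
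\[
\F_k/\F_{k+1}\;\cong\;\A_k(M)\qquad\text{for all $M$ and all $k$.}
\]
Thus the brane relations are complete when $\partial M$ is empty or connected, and one further relation for each boundary component suffices in general. Forgetting the marking amounts to taking coinvariants (see Corollary \ref{cor:unmarked}). One consequence (see Theorem \ref{thm:nosep}) is that $\bigcap_k\F_k\neq0$ for $S^1\times S^2$.

Next we prove (see Theorem \ref{thm:glue}) that any two composable cobordisms satisfy
\[
\nabla(M\cdot M')=\kappa^{m(M,M')}\,\nabla(M)\cdot\nabla(M').
\]
The product on the right is disjoint union of diagrams, $\kappa$ is a universal series of closed diagrams, and $m$ is a signature defect. We deduce (see Theorem \ref{thm:ptolemy}) a representation $\rho$ of the Ptolemy groupoid with the following property. If $W_1,\dots,W_k$ are Whitehead moves representing \emph{any} mapping class $f$, and $M_-,M_+$ are \emph{any} cobordisms, then
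\[
\nabla\big(M_-\cdot\Cyl(f)\cdot M_+\big)=\kappa^m\,\nabla(M_-)\cdot\rho(W_1)\cdots\rho(W_k)\cdot\nabla(M_+).
\]
Up to powers of $\kappa$, the representation is equivariant and is determined by finitely many constants in each genus. These powers cannot be removed (see Proposition \ref{prop:anomaly}).

The idea is as follows. The \AA rhus integral does not exist when the linking matrix is degenerate, but the class of its integrand modulo total derivatives does, and this class is still invariant under Kirby moves. The diagrammatic calculus we use and the plan of the invariance proof come from \cite[II]{BGRT}, and the handle slide formula comes from \cite{LMMO}. The Chern--Simons effective action on zero modes, defined up to canonical transformations by Cattaneo and Mn\"ev \cite{CM}, is an analytic counterpart of the construction; we do not compare the two.

\vskip .2cm
\noindent{\it Standard Notation.} Vector spaces and homology groups are rational unless otherwise stated. All $3$-manifolds are compact, connected and oriented. We write $\Sigma_g$ for the surface of genus $g$ with one boundary component.

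\section{Definitions}

\subsection{Jacobi diagrams}

\subsubsection{Definitions}
For a finite-dimensional vector space $V$, let $\mathcal B(V)$ be the completed space of Jacobi diagrams with legs colored by $V$, modulo AS, IHX and linearity in the colors. Let $\A(V)\subset\mathcal B(V)$ be spanned by the diagrams without struts. Both are algebras under disjoint union. The \emph{degree} of a diagram is its number of trivalent vertices, $\A_k(V)$ is the part of degree $k$, and $O(k)$ stands for terms of degree at least $k$. The closed diagrams form the algebra $\A(0)$, and $\theta$ is the theta graph.

A \emph{rooted} diagram has one further, uncolored leg. The letter $\xi$ always denotes a series of rooted diagrams without struts. The letter $\eta$ denotes one in which only the component of the root may be a strut. We write $\xi|_v$ for the result of coloring the root by $v$, and $\xi_\ell$ for the result of gluing the root to the leg $\ell$. If $v_\ell$ is the color of $\ell$ and $\alpha\in V^*$, set
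\[
\dv_\alpha\xi=\sum_\ell\alpha(v_\ell)\,\xi_\ell .
\]
Attaching the root of $\eta$ to a tripod with other legs colored $a,b$ gives $\eta[a,b]$. We write $\eta[a,*]$ if the last leg is a new root.

For a symmetric bilinear form $p$ on $V$, let $\Delta_p$ be the sum over unordered pairs of colored legs of the operation that glues $\ell$ to $\ell'$ with weight $p(v_\ell,v_{\ell'})$. These operators commute with each other and with $\dv_\alpha$. The operator $e^{\Delta_p}$ is the sum over all partial pairings of legs, so
\begin{equation}\label{eq:wick}
e^{\Delta_p}(\xi|_v)=(e^{\Delta_p}\xi)|_v+\dv_{p(v,\cdot)}e^{\Delta_p}\xi .
\end{equation}

\subsubsection{Gaussians}
Let $V$ have a finite basis $X$ with dual basis $\{x^*\}$. In subscripts we write $x$ for $x^*$. We regard a symmetric matrix $B$ indexed by $X$ both as a map $V^*\to V$ and as a sum of struts. A \emph{Gaussian} is an element $e^{B/2}P$ with $P\in\A(V)$, and $P$ is its \emph{amplitude}. We have
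\[
\dv_\alpha(e^{B/2}\xi)=e^{B/2}R_\alpha(\xi),\qquad\text{where}\quad R_\alpha(\xi)=\xi|_{B\alpha}+\dv_\alpha\xi .
\]
We call $R_y(\xi)$ a \emph{$y$-divergence}. For $J\subset X$, we call
\[
\g_J(\eta)=\sum_{x\in J}R_x\big(\eta[x,*]\big)
\]
a \emph{$J$-gauge relation}. The same names are used for Gaussians with these amplitudes. A $\{y\}$-gauge relation is a $y$-divergence. Also $\g_X=0$, since by IHX and AS the sum of all ways of attaching the root next to another leg of a diagram vanishes.

\begin{lemma}\label{lem:int}
Let $B$ be injective on a subspace $U'\subset V^*$, and let $\pi\colon V\to V/BU'$ be the projection. Let $p$ be a symmetric form on $V$ with $p(B\alpha,v)=\alpha(v)$ for all $\alpha\in U'$ and $v\in V$. Then
\[
\textstyle\int=\pi_*\,e^{-\Delta_p}\colon\ \A(V)\to\A(V/BU')
\]
is onto, and its kernel is spanned by the $R_\alpha(\xi)$ with $\alpha\in U'$.
\end{lemma}

\begin{proof}
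By \eqref{eq:wick}, the automorphism $e^{-\Delta_p}$ takes $R_\alpha(\xi)$ to $(e^{-\Delta_p}\xi)|_{B\alpha}$. These elements span the kernel of $\pi_*$.
\end{proof}

Such a $p$ exists because $B$ is symmetric. Suppose in particular that $Y\subset X$ indexes an invertible block of $B$, that $U'$ is spanned by the corresponding $y^*$, and that $p$ is the inverse block extended by zero. Then $\int P$ is the amplitude of the formal Gaussian integral of $e^{B/2}P$ over $Y$ \cite[II, \S2]{BGRT}. That integral only involves legs colored by $Y$, so it commutes with all operations on the other legs.

\subsubsection{Lie substitutions}
Let $\phi=(\phi_z)_{z\in X'}$ be a family of Lie series in variables $u_x$, $x\in X$. Draw $\phi_z$ as a sum of rooted trees, and let $z\cdot\phi_z$ be this sum with the root colored $z$. The \emph{kernel} of $\phi$ is $\K_\phi=\exp\sum_z z\cdot\phi_z$. For $F\in\mathcal B(V)$, let $\phi_*F$ be the sum of all ways of gluing all the $u_x$-legs of $\K_\phi$ to all the $x$-legs of $F$, for every $x$. This operation takes Gaussians to Gaussians. It acts on $B$, and on the lowest degree part of the amplitude, through the linear part of $\phi$.

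Write $\bch(u_1,\dots,u_r)=\log(e^{u_1}\cdots e^{u_r})$. Let
\[
\Omega=\exp\Big(\tfrac12\tr\log\frac{\sinh(\ad u/2)}{\ad u/2}\Big)
\]
be the wheels element, where $\tr(\ad u)^n$ is the wheel with $n$ legs. For a one-colored diagram $D$, let $\partial^x_DF$ be the sum of all ways of gluing all legs of $D$ to some $x$-legs of $F$.

\begin{lemma}\label{lem:subst}
Let $F$ be a Gaussian.
\begin{enumerate}
\item[(a)] Let $\psi$ be a Lie series. If $\phi'_z=e^{\ad\psi}\phi_z$ for $z\in J$ and $\phi'_z=\phi_z$ otherwise, then $\phi'_*F-\phi_*F$ is a $J$-gauge relation.
\item[(b)] Suppose that $\phi$ and $\phi'$ have the same linear part, that they agree when $u_y=0$, and that $\phi_y=\phi'_y=u_y$. Then $\phi'_*F-\phi_*F$ is a $y$-divergence.
\item[(c)] If $\phi_z=\bch(u_x,u_{x'})$ and the other variables are unchanged, then $\phi_*F$ differs from $(\partial^x_{\Omega^{-2}}F)|_{x=x'=z}$ by a $z$-divergence.
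\end{enumerate}
\end{lemma}

\begin{proof}
(a) Define $\phi^t$ like $\phi'$, with $t\psi$ in place of $\psi$. Then
\[
\frac{d}{dt}\K_{\phi^t}=\sum_{z\in J}\big(z\cdot[\psi,\phi^t_z]\big)\K_{\phi^t}=\sum_{z\in J}\dv_z\Big(\big(z\cdot[\psi,*]\big)\K_{\phi^t}\Big).
\]
Indeed, gluing the root to a $z$-leg of the kernel inserts $\phi^t_z$, and gluing it to the adjacent $z$-leg gives zero by AS. Let $e^{B'/2}\eta_t$ be the result of gluing $\psi\sqcup\K_{\phi^t}$ to $F$, with $\psi$ drawn as a sum of rooted trees. Integrating in $t$ gives
\begin{equation}\label{eq:conj}
\phi'_*F-\phi_*F=\pm\, e^{B'/2}\,\g_J\Big(\int_0^1\eta_t\,dt\Big),
\end{equation}
where the sign depends only on drawing conventions.

(b) We have $\K_{\phi'}-\K_\phi=\K_\phi D$, where every diagram of $D$ has no strut, no $y$-leg, and at least one $u_y$-leg. The only $y$-legs of $\K_\phi$ lie on the struts $y\cdot u_y$. Hence each term is recovered by turning one of those $u_y$-legs into the root and applying $\dv_y$.

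(c) Put $u=u_x$ and $v=u_x+u_{x'}$. Then
\[
\bch(u,v-u)=v+\Xi(u,v),\qquad \Xi=N(\ad u)\,v+(\text{terms with at least two $v$'s}),
\]
where $1+N(t)=(e^t-1)/t$. The relevant factor of the kernel is $e^{z\cdot v}e^{z\cdot\Xi}$. For a rooted diagram $D$,
\[
\dv_z(e^{z\cdot v}D)=e^{z\cdot v}(D|_v+\dv_zD).
\]
So, modulo $z$-divergences, a $v$-leg outside $e^{z\cdot v}$ may be replaced by minus the sum of its gluings to the $z$-legs outside $e^{z\cdot v}$. Remove all the $v$-legs of $e^{z\cdot\Xi}$ in this way. Each tree of $z\cdot\Xi$ has one $z$-leg and at least one $v$-leg. Therefore only the trees $z\cdot N(\ad u)v$ contribute, and they are glued into cycles. The result is
\[
\exp\sum_{n\geq1}\frac{(-1)^n}{n}\tr N(\ad u)^n=\exp\Big(-\tr\log\frac{e^{\ad u}-1}{\ad u}\Big)=\Omega^{-2},
\]
because $\tr\ad u=0$. The remaining factor $e^{z\cdot v}$ sets $x=x'=z$.
\end{proof}

\subsection{Cobordisms and their presentations}\label{sec:cob}
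A \emph{cobordism from $g$ to $g'$} is a $3$-manifold with one distinguished boundary component, parametrized as $\Sigma_g\cup(S^1\times I)\cup\Sigma_{g'}$. It may have further parametrized boundary components, which we call \emph{cavities}. Any $3$-manifold with parametrized boundary becomes a cobordism from $0$ to $0$ when a ball is removed. This changes none of the spaces defined below, and we do it tacitly. Stacking $M'$ on top of $M$ gives $M\cdot M'$. Gluing two manifolds along a boundary component of genus $g$ is the special case of a composite $0\to g\to0$.

A \emph{presentation} is a framed oriented graph $T$ in the cube consisting of:
\begin{itemize}
\item a link $L$;
\item $g$ bottom arcs and $g'$ top arcs, each joining two adjacent points of the bottom or the top face;
\item for each cavity of genus $h$, a \emph{bouquet}, that is, a coupon with $2h$ points on its upper side joined in adjacent pairs by $h$ arcs.
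\end{itemize}
It presents the cobordism obtained by removing a neighborhood of the arcs and coupons and doing surgery on $L$. Top and bottom arcs are oriented so as to match. The stacked graph $T\cdot T'$ presents $M\cdot M'$, the arcs that close up being added to the surgery link.

We use Kirby's theorem in its form for ribbon graphs; see \cite[Chapters II and IV]{T}. Every cobordism has a presentation. Any two are related by isotopy, reversal of a component of $L$, addition or removal of a split $\pm1$-framed unknot $O_\pm$, and slides of an arc or a component of $L$ over another component of $L$. The same holds for a cobordism containing a framed link, which is also allowed to slide over $L$.

Let $X$ be the set of arcs and closed components of $T$, and let $E$ be the exterior of $T$. Then $V=H_1(E)$ has basis $X$, where $x$ stands for the class of the meridian $\mu_x$. Let $B$ be the linking matrix. The longitude $\lambda_x$ has class $Bx^*$.

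\subsection{The Kontsevich integral}\label{sec:Z}
Let $Z$ be the Kontsevich integral of framed q-tangles as in \cite[\S2.2]{ABMP}. It takes the value $\sqrt\nu$ on cups and caps, where $\nu$ is the value of the unknot. We use a rational even Drinfeld associator $\Phi(t_{12},t_{23})$ \cite{Dr}; it is the exponential of a Lie series without linear terms. Let $\chi$ be the Poincar\'e--Birkhoff--Witt isomorphism. We need three facts.
\begin{enumerate}
\item[(Z1)] $Z$ is a group-like, multiplicative isotopy invariant, and $\chi^{-1}\nu=\Omega$ \cite{BLT}. A power of $\nu$ slides freely along the strand that carries it.
\item[(Z2)] $Z$ commutes with deleting, reversing and doubling any component of a q-tangle. For doubling this uses evenness \cite{LM}; see also \cite[(2.5)]{ABMP}.
\item[(Z3)] Under $\chi^{-1}$, deleting, reversing and doubling an arc become the obvious linear substitutions. Concatenating arcs $x,x'$ becomes the Lie substitution $\bch(u_x,u_{x'})$ \cite[II, Proposition 5.4]{BGRT}.
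\end{enumerate}

Fix bracketings for the ends of the top arcs, the bottom arcs and the coupons, the same at top and bottom. Nothing below depends on which ones are fixed. Cut a presentation $T$ into horizontal slices, each of which is an elementary q-tangle or creates one coupon with its ends bracketed together. Give each coupon slice the empty diagram. Choose a \emph{dot} on each component of $L$, between two slices. Compose the values of the slices, leaving the components of $L$ cut at the dots and the arcs cut at the coupons. Insert one more factor $\nu$ on each component of $L$ and on each top arc, and apply $\chi^{-1}$. The result is a Gaussian
\[
\check Z(T)=e^{B/2}P_T,\qquad P_T=1+O(1).
\]
It is important that we never pass to diagrams on circles. Triple linking numbers, for instance, would be lost there.

\subsection{The space $\A(M)$}\label{sec:AM}
Consider Jacobi diagrams without struts whose legs $\ell$ are colored by pairwise disjoint rational $1$-cycles $c_\ell$ in the interior of $M$. Let $\A(M)$ be the degree completion of their span modulo AS, IHX, linearity in each color, and the following two relations.

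\smallskip
\noindent\emph{Brane relation.} For a $2$-chain $S$ whose boundary, possibly zero, misses the other colors,
\[
\xi|_{\partial S}=\sum_\ell(S\cdot c_\ell)\,\xi_\ell .
\]
Signs are such that $S\cdot c=\lk(\partial S,c)$ in a ball.

\smallskip
\noindent\emph{Boundary relation.} For a symplectic basis $a_i,b_i$ of a component of $\partial M$, pushed to distinct depths in a collar that misses the other colors,
\[
\sum_i\eta[a_i,b_i]=0 .
\]

By linearity and the brane relation, the last sum does not depend on the basis or on the depths; exchanging the depths of $a_i$ and $b_i$ costs a diagram with a looped edge, which vanishes. The first relation is that of \cite{Ga}. For a closed surface times an interval, the second appears in \cite{HM}. Diffeomorphisms act on these spaces in the evident way.

Let $T$ present $M$, and let $D$ be a diagram colored in $E$. Its \emph{symbol} $\langle D\rangle\in\A(V)$ is the sum over all partial pairings of its legs. Each pair is glued with weight the linking number of its colors in the cube, and each remaining leg is colored by its class in $V$. Let $\A(T)$ be the quotient of $\A(V)$ by the $y$-divergences for the components $y$ of $L$ and the $J$-gauge relations for the bouquets $J$.

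\begin{lemma}\label{lem:symbol}
The symbol induces an isomorphism $\A(M)\cong\A(T)$. The boundary relation for the distinguished component follows from the other relations.
\end{lemma}

\begin{proof}
Let $\A'$ be the space of diagrams colored in $E$ modulo AS, IHX, linearity and the brane relations for chains in $E$. By definition,
\begin{equation}\label{eq:symbol}
\langle\xi|_c\rangle=\langle\xi\rangle|_{[c]}+\sum_\ell\lk(c,c_\ell)\,\langle\xi_\ell\rangle .
\end{equation}
Hence the symbol is defined on $\A'$. Coloring legs by small disjoint meridians gives a right inverse $\A(V)\to\A'$. This map is onto, by the brane relation and induction on the number of legs. So $\A'\cong\A(V)$.

Colors in $M$ can be pushed into $E$ by general position, and two ways of doing so differ by the discs that the $\lambda_y$ bound in $M$. A $2$-chain in $M$ with boundary in $E$ is homologous, relative to its boundary, to a chain in $E$ plus a combination of these discs. So $\A(M)$ is the quotient of $\A'$ by the boundary relations and by the elements $\xi|_{\lambda_y}$, with $\lambda_y$ close to $y$. By \eqref{eq:symbol},
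\[
\langle\xi|_{\lambda_y}\rangle=R_y\langle\xi\rangle,\qquad
\Big\langle\sum_{x\in J}\eta[\mu_x,\lambda_x]\Big\rangle=\g_J\langle\eta\rangle .
\]
For the distinguished component, $J$ is the set of top and bottom arcs. Its relation follows from the others because $\g_X=0$.
\end{proof}

Put $H=H_1(M)$. Let $H^\partial\subset H$ be the image of $H_1(\partial M)$, and let $K\subset H^*$ be its annihilator. Fix a framed link $b^\partial$ in a collar of $\partial M$ that gives a basis of $H^\partial$. Complete it to a framed link $b$ that gives a basis of $H$. Coloring legs by parallel copies of the components of $b$ defines a map $\beta\colon\A(H)\to\A(M)$.

\begin{lemma}\label{lem:beta}
The map $\beta$ is onto and depends only on $b^\partial$. If $\partial M$ is empty or connected, its kernel is spanned by the $\dv_\alpha\xi$ with $\alpha\in K$.
\end{lemma}

\begin{proof}
Let $U\subset V^*$ be spanned by the $y^*$ for $y\subset L$, so that $H=V/BU$. The subspace $H^\partial$ is spanned by the classes of $x$ and $Bx^*$ for the arcs $x$. It follows that $K=U\cap\ker B$.

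Apply Lemma \ref{lem:int} to a complement $U'$ of $K$ in $U$. It identifies the quotient of $\A(V)$ by all $R_\alpha(\xi)$, $\alpha\in U$, with the quotient of $\A(H)$ by all $\dv_\alpha\xi$, $\alpha\in K$. Moreover
\[
\textstyle\int\langle\beta D\rangle=e^{\Delta_q}D,
\]
where $q$ is the form on $H$ whose matrix in the basis $b$ is the linking matrix of $b$ minus the matrix of $p$. The operator $e^{\Delta_q}$ is invertible and commutes with every $\dv_\alpha$. This proves surjectivity, and also the last assertion, since in that case $M$ has a presentation without bouquets.

Let $q'$ come from another completion of $b^\partial$. Then $q-q'$ vanishes on $H^\partial\times H^\partial$, so it is a sum of symmetric products $\alpha\cdot\alpha'$ with $\alpha\in K$. The image of $\Delta_{\alpha\cdot\alpha'}$ lies in that of $\dv_\alpha$. Thus $e^{\Delta_q}$ and $e^{\Delta_{q'}}$ agree modulo the relations.
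\end{proof}

\section{The invariant $\nabla$}

\subsection{The invariant of cobordisms}
Let $\zeta_\pm=\int P_{O_\pm}\in\A(0)$. One has $\zeta_\pm=1\mp\theta/16+O(3)$; see \cite{BL}. Write
\[
\zeta_\pm=\delta\,\kappa^{\pm1},
\]
where $\delta,\kappa\in\A(0)$ have constant term $1$. Let $T$ present a cobordism $M$ from $g$ to $g'$, and let $L$ have $n$ components and signature $\sigma(L)$. We define
\begin{equation}\label{eq:def}
\nabla(M)=\delta^{-n-g'}\,\kappa^{-\sigma(L)}\;[P_T]\prod_{x\text{ top arc}}\Omega^{-2}(\lambda_x)\ \in\ \A(M).
\end{equation}
Here $[P_T]$ is the class of $P_T$ in $\A(T)\cong\A(M)$, and $\Omega^{-2}(\lambda_x)$ has its legs colored by parallel copies of $\lambda_x$ in a collar of the top. By \eqref{eq:symbol}, multiplying by $\Omega^{-2}(\lambda_x)$ amounts to applying $\partial^x_{\Omega^{-2}}$ to $\check Z(T)$.

For a rational homology sphere, \eqref{eq:def} is the definition of the \AA rhus integral. In particular, $\nabla=Z^{LMO}$ for integral homology spheres \cite[III]{BGRT}.

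\begin{theorem}\label{thm:inv}
The element $\nabla(M)$ does not depend on the presentation, the slicing or the dots. If $f\colon M\to M'$ is a diffeomorphism of cobordisms, then $f_*\nabla(M)=\nabla(M')$.
\end{theorem}

\begin{proof}
The last factor in \eqref{eq:def} depends only on the boundary, so we ignore it.

\smallskip\noindent\emph{Dots.} Two dots cut a component $y$ of $L$ into two arcs. The two resulting Gaussians come from a single one by the substitutions $\bch(u_1,u_2)$ and $\bch(u_2,u_1)=e^{-\ad u_1}\bch(u_1,u_2)$. By Lemma \ref{lem:subst}(a) they differ by a $y$-divergence.

\smallskip\noindent\emph{Slicing and isotopy.} Move each dot to a cup oriented from left to right, inserting a zigzag if there is no such cup. A dotted cup is a coupon with two ends, apart from a factor $\sqrt\nu$ that slides along the strand. So in this step we may treat the components of $L$ as bouquets.

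A \emph{tail} for a bouquet is a framed arc $w$ from the bottom of the cube to the lower side of its coupon, otherwise disjoint from $T$. Choose disjoint tails for all bouquets, starting at fixed points to the left of the bottom arcs. Let $T^+$ be the q-tangle obtained by pulling each coupon down its tail and deleting it. Thus each tail is replaced by a cable, and $T^+$ consists of arcs only. Give $\check Z(T^+)$ the same extra powers of $\nu$ as $\check Z(T)$.

Refine the slicing of $T$ to include the tails. Let $F$ be the resulting Gaussian, in which each tail is one more arc. Apply (Z2) and (Z3) slice by slice. Deleting the tails gives $\check Z(T)=\phi_*F$ with $\phi_x=u_x$. Cabling them gives $\check Z(T^+)=\phi'_*F$, where
\[
\phi'_x=\bch(u_w,u_x,-u_w)=e^{\ad u_w}u_x
\]
for the arcs $x$ of the bouquet with tail $w$. By Lemma \ref{lem:subst}(a), $\check Z(T)$ and $\check Z(T^+)$ differ by gauge relations, whatever the slicing and the tails. An isotopy of $T$ carries tails to tails and induces an isotopy of $T^+$, under which $Z(T^+)$ is invariant. Hence $[P_T]$ is invariant.

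\smallskip\noindent\emph{Reversal and stabilization.} Reversing $y$ acts on $\check Z(T)$ and on symbols by $y\mapsto-y$. Adding $O_\pm$ multiplies $[P_T]$ by $\zeta_\pm$, which the normalization cancels.

\smallskip\noindent\emph{Slides.} We repeat the computation of \cite{LMMO}, since we need it on intervals. Let $T'$ be obtained by sliding $x$ over $y$. After an isotopy and possibly a reversal of $y$, the band is short and lies at a level where $x$ and $y$ are adjacent, antiparallel and bracketed together. Put the dot of $y$ at this level, and the dot of $x$, if any, elsewhere.

Let $A$ be the q-tangle $x(y'y)\to y$ that caps off $x$ and $y'$. Then $T'$ is obtained by doubling $y$ into $y'y$ and inserting, at this level, $A$ followed by its mirror image. Put the new dot of $y$ between these two. Viewing $Z(A)$ as a diagram on the parallel strands $y',y$, we claim that
\[
Z(A)=\Delta(\sqrt\nu)\,(1\otimes\nu^{-1/2}),
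\]
where $\Delta$ denotes doubling.

Indeed, the doubled cap $(12)(34)\to\emptyset$ has value $\Delta(\sqrt\nu)$ by (Z2). It is the composite of the rebracketing $(12)(34)\to1(2(34))$, the tangle $A$ on the last three strands, and a single cap. The rebracketing contributes $\Phi^{\pm1}(t_{12},t_{23}+t_{24})$. On diagrams with no other ends, $t_{12}+t_{23}+t_{24}$ acts as minus an isolated chord on the second strand, which is central. So the two arguments of $\Phi$ commute there, and $\Phi$ acts as $1$. This proves the claim, and the mirror image has the same value.

These two factors and the extra $\nu$ on $y$ slide together to give $\Delta(\nu)$. Let the band cut $x$ into $x_1,x_2$, and let $F$ be the Gaussian of $T$ with this extra cut. We have shown that $\check Z(T')=\phi'_*F$, where
\[
\phi'_x=\bch(u_{x_1},u_y,u_{x_2}),\qquad\phi'_y=u_y .
\]
By Lemma \ref{lem:subst}(b), we may replace $\phi'_x$ by $\bch(u_{x_1},u_{x_2})+u_y$ at the cost of a $y$-divergence. This gives $\check Z(T)$ with the substitution $y\mapsto y+x$. Symbols transform in the same way, because the old meridian of $y$ encircles both $y$ and $y'$, and linking numbers of cycles away from the slide do not change.

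\smallskip\noindent\emph{Naturality.} So far, every sequence of moves induces a diffeomorphism $f'$ with $f'_*\nabla(M)=\nabla(M')$. Given $f$, apply Kirby's theorem to $(M,b)$ and $(M',f(b))$, with $b$ as in Lemma \ref{lem:beta}. We obtain such an $f'$ with $f'(b)$ isotopic to $f(b)$. Since $\beta$ is onto, $f'_*=f_*$.
\end{proof}

\subsection{Universality of $\nabla$}

\subsubsection{Y-graphs and finite type invariants}\label{sec:fti}
We refer to \cite{GGP,Habiro} for Y-graphs. Let $C$ be a union of $k$ disjoint Y-graphs in $E$. The manifold $M_C$ is obtained by surgery on a link $L(C)$ with $6k$ components. These are the $3k$ leaves $s$ and, for each leaf, a $0$-framed component $\bar s$ that clasps it once. The three components $\bar s$ of a Y-graph form Borromean rings, and they do not link anything outside a neighborhood of $C$. If $\mathsf L$ is the linking matrix of the leaves, then the linking matrix of $L(C)$ in the order $(\bar s,s)$ and its inverse are
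\[
\begin{pmatrix}0&I\\ I&\mathsf L\end{pmatrix},\qquad
\begin{pmatrix}-\mathsf L&I\\ I&0\end{pmatrix}.
\]
Hence Gaussian integration over these $6k$ variables leaves $B$ unchanged. On amplitudes it is the sum over partial pairings given by the rule
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{glue $\bar s$ to $\bar s'$ with weight $\lk(s,s')$, and $\bar s$ to $s$ with weight $-1$;}\\
\text{then substitute $\bar s\mapsto-[s]$ and $s\mapsto0$.}
\end{gathered}
\end{equation}
By Lemma \ref{lem:int} and the remark after it, this gives an isomorphism $\A(M_C)\to\A(M)$. By \eqref{eq:rule}, it is the identity on diagrams colored outside a neighborhood of $C$.

There is also a Mayer--Vietoris isomorphism $H_1(M_C)\to H_1(M)$. Let $\Y(M)$ be the set of pairs $(M',h)$, where $M'$ is obtained from $M$ by surgeries along Y-graphs and $h\colon H_1(M')\to H_1(M)$ is the resulting isomorphism. Pairs are taken up to diffeomorphisms that respect the boundary parametrization and $h$. The marking $h$ carries no information when $H^\partial=H$, for instance for homology cylinders.

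Use the same link $b^\partial$ for all these manifolds. The isomorphisms above intertwine the maps $\beta$, because $b$ may be chosen away from $C$. By Lemma \ref{lem:beta}, the resulting isomorphism $\A(M')\to\A(M)$ depends only on $h$. By Theorem \ref{thm:inv}, we obtain a linear map
\[
\nabla\colon\ \cH(M):=\Q\,\Y(M)\longrightarrow\A(M).
\]

The \emph{Goussarov--Habiro filtration} $\F_k=\F_k(M)\subset\cH(M)$ is spanned by the elements
\[
[M';C]=\sum_{C'\subset C}(-1)^{|C'|}M'_{C'},
\]
where $M'\in\Y(M)$ and $C$ is a union of $k$ disjoint Y-graphs in $M'$. Since $[M_{C_1};C]=[M;C]-[M;C\cup C_1]$ for a further Y-graph $C_1$, the quotient $\F_k/\F_{k+1}$ is spanned by the elements $[M;C]$. Let $D(C)\in\A_k(M)$ be the union of $k$ tripods whose legs are colored by the leaves of $C$.

\begin{theorem}\label{thm:univ}
For every $3$-manifold $M$ and every $k$, the invariant $\nabla$ maps $\F_k$ to series of degree at least $k$ and induces an isomorphism
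\[
\gr\nabla\colon\ \F_k/\F_{k+1}\xrightarrow{\ \cong\ }\A_k(M),\qquad[M;C]\longmapsto\pm D(C).
\]
Thus $\nabla$ is universal among rational finite type invariants on $\Y(M)$.
\end{theorem}

The sign depends only on $k$ and on orientation conventions. The usual theory, without markings, follows at once. Let $\Gamma$ be the group of automorphisms $\gamma$ of $H$ such that $(M,\gamma)\in\Y(M)$. It fixes $H^\partial$, and it acts on $\A(M)$ through $\beta$.

\begin{corollary}\label{cor:unmarked}
For the unmarked manifolds obtained from $M$ by surgery along Y-graphs, the image of $\nabla$ in the coinvariants $\A(M)_\Gamma$ is universal, and the $k$th graded quotient is $\A_k(M)_\Gamma$. If $M$ is closed with first Betti number $r$, this quotient is
\[
\Big(\A_k(\Q^r)\big/\big\langle\dv_\alpha\xi\ :\ \alpha\in(\Q^r)^*\big\rangle\Big)_{GL(r,\Z)} .
\]
\end{corollary}

\begin{proof}
The set of unmarked manifolds is $\Y(M)/\Gamma$, and its filtration is the image of the marked one. The isomorphism $\cH(M)/\F_{k+1}\cong\bigoplus_{j\le k}\A_j(M)$ is equivariant, and $\Gamma$ preserves each summand. Now take coinvariants.

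If $M$ is closed, then $\Gamma$ preserves the integral lattice in $H$. By Matveev's theorem \cite{Mat}, $\Y(M)$ contains the connected sum of a rational homology sphere with $r$ copies of $S^1\times S^2$. Diffeomorphisms of that manifold realize all of $GL(r,\Z)$. Lemma \ref{lem:beta} finishes the proof.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:univ}}
We use two known results about integral homology handlebodies $Q$.
\begin{enumerate}
\item[(H1)] Clasper calculus gives $\dim\F_k(Q)/\F_{k+1}(Q)\leq\dim\A_k(H_1(Q))$ \cite[Theorem 1]{Ga}; see also \cite[\S3.2.3]{ABMP}.
\item[(H2)] If $Q'$ is an integral homology handlebody with the same parametrized boundary, and the maps from $H_1(\partial Q;\Z)$ to $H_1(Q;\Z)$ and $H_1(Q';\Z)$ have the same kernel, then $Q'\in\Y(Q)$ \cite{Habegger}; see also \cite[\S3.2]{Ma1}.
\end{enumerate}

\smallskip\noindent\emph{Step 1: the leading term.} This is the usual locality argument; compare \cite[\S3.2.4]{ABMP}. Draw each copy of the Borromean rings in $L(C)$ as the closure of a commutator pure braid on three strands. For $C'\subset C$, let $L_{C'}$ be obtained by making this braid trivial for the Y-graphs not in $C'$. Then $T\cup L_{C'}$ presents $M_{C'}$, and its linking matrix does not depend on $C'$. The integration \eqref{eq:rule} gives the identification of $\A(M_{C'})$ with $\A(M)$, since it fixes the diagrams colored away from $C$.

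The commutator braid has zero linking matrix and triple linking number $\pm1$. So its value under $\chi^{-1}Z$ is $1\pm(\text{tripod})+O(2)$. Choose slicings that differ only at these $k$ braids. By (Z3), the amplitude of $\sum(-1)^{|C'|}\check Z(T\cup L_{C'})$ is, up to sign, a union of $k$ tripods colored by the $\bar s$, plus $O(k+1)$. By \eqref{eq:rule}, its integral is $\pm\langle D(C)\rangle+O(k+1)$. The normalization in \eqref{eq:def} is the same for all $C'$ and has constant term $1$. Therefore
\begin{equation}\label{eq:lead}
\nabla([M;C])=\pm D(C)+O(k+1).
\end{equation}
The same holds with any element of $\Y(M)$ in place of $M$, so $\gr\nabla$ is defined.

Every diagram with legs colored by $X$ is, up to sign, the symbol of some $D(C)$. Take a small meridian as the leaf for each leg, and a small Hopf link of leaves for each internal edge. Hence $\gr\nabla$ is onto.

\smallskip\noindent\emph{Step 2: exteriors of arcs.} If $T$ consists of top and bottom arcs only, then its exterior is an integral homology handlebody and $\A(T)=\A(V)$. By Step 1 and (H1), the theorem holds in this case.

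\smallskip\noindent\emph{Step 3: reduction.} For general $T$, choose tails and form $T^+$ as in the proof of Theorem \ref{thm:inv}. Let $Q$ be its exterior, so that $\A(Q)=\A(V)$. The manifold $M$ is obtained from $Q$ by filling in the tails and the surgery tori. This filling defines a filtered map
\[
j\colon\cH(Q)\to\cH(M).
\]
Since $M\setminus Q$ is a neighborhood of a graph, any Y-graphs in $M$ can be isotoped into $Q$. Thus $\gr j$ is onto. By \eqref{eq:lead}, the maps $\gr\nabla$ carry $\gr j$ to the quotient map $\A(V)\to\A(T)$.

By Step 2, it now suffices to show that each defining relation of $\A(T)$ of degree $d$ is the leading term of $\nabla(r)$ for some $r\in\F_d(Q)$ with $j(r)=0$.

\smallskip\noindent\emph{Step 4: divergences.} Let $\xi$ be a rooted diagram of degree $k$, and let $y$ be a component of $L$. Realize $\xi$ by Y-graphs $C\subset Q$ as in Step 1, taking for the root the leaf $\lambda_y$, close to $y$ and framed by the boundary torus of a neighborhood of $y$. By \eqref{eq:symbol}, $\langle D(C)\rangle=\pm R_y(\xi)$. In $M$ this leaf bounds a disc that is compatible with its framing and misses the rest of $C$. Surgery on a Y-graph with such a leaf is trivial \cite{GGP,Habiro}. Hence $r=[Q;C]$ satisfies $j(r)=[M;C]=0$.

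\smallskip\noindent\emph{Step 5: gauge relations.} Let $J$ be a bouquet of $T$. Let $C\subset Q$ consist of $k\geq0$ Y-graphs, and let $c\subset Q$ be a knot away from $C$. Regard the arcs of $J$ in $T^+$ as attached to a coupon just above the bottom, with a short straight tail. Let $w$ be the band sum of this tail with $c$, along a band that misses $C$.

Pulling the coupon down along $w$ gives a new tangle. Its exterior $Q'$ contains $C$. Its linking matrix is again $B$, so $Q'\in\Y(Q)$ by (H2). The identification $\A(Q')\cong\A(Q)$ is the identity on symbols, as one sees by taking the meridians for $b$. Filling in the tails forgets the difference between $Q$ and $Q'$. So
\[
r=[Q';C]-[Q;C]\qquad\text{satisfies}\qquad j(r)=0 .
\]

We compute $\nabla(r)$. For $C'\subset C$, form the Gaussian of the sliced graph together with $L_{C'}$ and the extra arc $w$. Let $F$ be the alternating sum of these Gaussians, integrated over the variables of $L(C)$. The linking coefficients of $w$ with the other components are those of $c$. Step 1 applies to $F$ with $w$ treated as one more arc. So the amplitude of $F$ is $\pm\langle D(C)\rangle+O(k+1)$, where the class of a leaf $s$ now includes the term $\lk(s,c)\,w$.

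Up to normalization, $\nabla(r)$ is the amplitude of $\phi'_*F-\phi_*F$, where $\phi$ deletes $w$ and $\phi'$ conjugates the variables of $J$ by $u_w$. Apply \eqref{eq:conj} with $\psi=u_w$. The lowest degree part of $\eta_t$ comes from the terms of $F$ with exactly one $w$-leg, which becomes the root. That leg lies either on a strut of the Gaussian or on the amplitude. Therefore
\[
\nabla(r)=\pm\,\g_J(\eta)+O(k+2),
\]
where $\eta$ is the symbol of the union of $D(C)$ with a strut from the root to a leg colored $c$. By Step 2, $r\in\F_{k+1}(Q)$.

Finally, every $\eta$ of degree $k$ is a combination of such symbols. If the root lies on a strut with other end $x$, take for $c$ a small meridian of $x$. Otherwise, realize the root by a small unknotted leaf and take for $c$ a meridian of that leaf. This completes the proof.\qed

\subsection{Manifolds with the same finite type invariants}
Garoufalidis \cite{Ga} observed that closed diagrams vanish in the graded quotients of a closed manifold with $b_1>0$. In the presence of a summand $S^1\times S^2$, we can prove an exact statement to all orders.

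\begin{theorem}\label{thm:nosep}
Let $M$ be a $3$-manifold and $N$ an integral homology sphere. No rational finite type invariant distinguishes $M\#(S^1\times S^2)$ from $M\#(S^1\times S^2)\#N$. In particular, $\bigcap_k\F_k(S^1\times S^2)$ is infinite-dimensional.
\end{theorem}

\begin{proof}
The sphere $N$ is obtained from $S^3$ by surgery along Y-graphs \cite{Mat}. Use split presentations, with a $0$-framed unknot $x$ for $S^1\times S^2$. The two values of $\nabla$ differ by the factor $\nabla(N)\in\A(0)$, which has constant term $1$. By Theorem \ref{thm:univ}, it suffices to show that $\Theta\,\chi^{-1}(\nu^2)$ is an $x$-divergence for every nonempty connected closed diagram $\Theta$.

By \cite[Lemma 5.1]{BLT}, $\partial_D\Omega=\langle D,\Omega\rangle\,\Omega$ for every $D$, where $\langle D,\Omega\rangle$ is the closed part of $\partial_D\Omega$. With Lemma \ref{lem:subst}(c), this shows that $\chi^{-1}(\nu^2)$ equals $\langle\Omega^{-2},\Omega\rangle\,\Omega^2$ modulo divergences.

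Let $\omega=\log\Omega$. Write $\square$ for the sum of all ways of gluing an ordered pair of legs of a diagram, and $\circ$ for the sum of all ways of joining two diagrams along one leg. The two-legged wheel has coefficient $1/48$ in $\omega$. So, taking $D$ to be a strut, we get
\[
\square\omega+\omega\circ\omega=\theta/24 .
\]
Let $\dot\omega$ be obtained from $\omega$ by multiplying each wheel by its number of legs. Multiplying each term of the last identity by its number of legs plus two gives
\begin{equation}\label{eq:dot}
\square\dot\omega+2\,\dot\omega\circ\omega=\theta/12 .
\end{equation}
Let $\xi$ be the sum of all ways of turning one leg of $\dot\omega$ into the root. Then \eqref{eq:dot} says that $\dv_x(\Omega^2\xi)=\Omega^2\,\theta/12$.

Delete a non-separating vertex from $\Theta$ and antisymmetrize the three new legs. Call the result $\tau$. By Vogel \cite[\S3]{V}, inserting $\tau$ at a trivalent vertex is a well-defined operator on connected diagrams, independent of the vertex. It takes $\theta$ to $\pm\Theta$. Apply it to \eqref{eq:dot}, always at a vertex of $\dot\omega$. We obtain $\dv_x(\Omega^2\,\tau\xi)=\pm\Omega^2\,\Theta/12$, as required.

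The last assertion follows from the uniqueness of prime decompositions.
\end{proof}

\section{Diagrammatic formulation of gluing}\label{sec:glue}
Let $M$ be a cobordism from $g$ to $g'$, and let $M'$ be one from $g'$ to $g''$. Disjoint union of colored diagrams defines an associative product
\[
\A(M)\times\A(M')\to\A(M\cdot M').
\]
It is well defined because the brane relations and the relations of the cavities persist in $M\cdot M'$, and these imply all the others by Lemma \ref{lem:symbol}. This one product covers the stacking, shelling and pairing operations of \cite[\S4]{ABMP}.

Let $T$ and $T'$ be presentations, and let $L,L',L''$ be the surgery links of $T$, $T'$ and $T\cdot T'$. Set
\[
m(M,M')=\sigma(L)+\sigma(L')-\sigma(L'').
\]
This integer is unchanged by the moves of \S\ref{sec:cob}. By Wall's formula it is a Maslov index of three Lagrangians in $H_1(\Sigma_{g'})$, determined by the homology of the cobordisms. It is the usual anomaly of quantum invariants; see \cite[IV.7]{T} and \cite{GM}.

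\begin{theorem}\label{thm:glue}
For all composable cobordisms $M$ and $M'$,
\[
\nabla(M\cdot M')=\kappa^{m(M,M')}\,\nabla(M)\cdot\nabla(M').
\]
Moreover, $\nabla(\Sigma_g\times I)=1$.
\end{theorem}

\begin{proof}
Each top arc $x$ of $T$ joins a bottom arc $x'$ of $T'$ to form a component $z$ of $L''$. Cycles in the two cubes do not link each other. So, on symbols, the product is disjoint union followed by the substitutions $x=x'=z$.

Slice $T\cdot T'$ by the slicings of $T$ and $T'$, and put the dot of $z$ on the common face. The extra $\nu$ on $x$ serves as the extra $\nu$ on $z$. By (Z3), $\check Z(T\cdot T')$ is obtained from $\check Z(T)\check Z(T')$ by the substitutions $\phi_z=\bch(u_x,u_{x'})$. By Lemma \ref{lem:subst}(c),
\[
[P_{T\cdot T'}]=\Big([P_T]\prod_x\Omega^{-2}(\lambda_x)\Big)\cdot[P_{T'}].
\]
The link $L''$ has $g'$ more components than $L\cup L'$, so the powers of $\delta$ in \eqref{eq:def} agree. The powers of $\kappa$ differ by $m(M,M')$.

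The cylinder is presented by $g$ copies of a $0$-framed circle that clasps one top arc and one bottom arc. The composite of two such presentations has as its link $g$ chains of three $0$-framed circles. All these signatures vanish. Hence $\nabla(\Sigma_g\times I)$ is an idempotent with constant term $1$ in a complete graded algebra, and so it equals $1$.
\end{proof}

\section{Ptolemy groupoid representations}
Fix $\Sigma=\Sigma_g$ with $g\geq1$, and let $MC$ be its mapping class group. The space $\A_\Sigma=\A(\Sigma\times I)$ is an algebra under the product of \S\ref{sec:glue}, and $MC$ acts on it. It is spanned by the diagrams whose colors lie in distinct levels $\Sigma\times\{t\}$. By the brane relation, such a diagram depends only on the homology classes of its colors. So the action factors through $Sp(2g,\Z)$, and in each degree it is a quotient of a sum of tensor powers of $H_1(\Sigma)$.

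\subsection{The representation $\rho$}
The objects of the Ptolemy groupoid $\Pt(\Sigma)$ are the marked bordered uni-trivalent fatgraphs in $\Sigma$. There is exactly one morphism between any two objects, and it is a composite of Whitehead moves. The group $MC$ acts freely on the objects, with finitely many orbits of objects and of moves; see \cite{P} and \cite[\S5.2]{ABMP}.

Choose one fatgraph in each orbit, and call one of them $G_0$. For any $G$, let $f_G$ be the mapping class that takes the chosen representative of its orbit to $G$. Let $I(G,G')$ be $\Sigma\times I$ with its bottom parametrized by $f_G$ and its top by $f_{G'}$. Thus $I(G_0,f(G_0))$ is the mapping cylinder $\Cyl(f)$. Set
\[
\rho_0(G,G')=\nabla(I(G,G'))\in\A_\Sigma,\qquad m(G,G',G'')=m\big(I(G,G'),I(G',G'')\big).
\]
For a Whitehead move $W\colon G\to G'$, define
\[
\rho(W)=\kappa^{m(G_0,G,G')}\rho_0(G,G').
\]

\begin{theorem}\label{thm:ptolemy}
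The map $\rho$ is a representation of $\Pt(\Sigma)$ in the group of units of $\A_\Sigma$. For every $f\in MC$, the elements $\rho(f(W))$ and $f_*\rho(W)$ differ by an integer power of $\kappa$.

Let $f\in MC$ be represented by Whitehead moves
\[
G_0\xrightarrow{W_1}G_1\xrightarrow{W_2}\cdots\xrightarrow{W_k}f(G_0).
\]
Then $\rho(W_1)\cdots\rho(W_k)=\nabla(\Cyl(f))$. For any cobordism $M_-$ ending at $g$ and any cobordism $M_+$ starting at $g$,
\[
\nabla\big(M_-\cdot\Cyl(f)\cdot M_+\big)=\kappa^{m}\,\nabla(M_-)\cdot\rho(W_1)\cdots\rho(W_k)\cdot\nabla(M_+),
\]
where $m=m(M_-,\Cyl(f))+m(M_-\cdot\Cyl(f),M_+)$.
\end{theorem}

\begin{proof}
We have $I(G,G')\cdot I(G',G'')=I(G,G'')$, where the gluing map is the identity of $\Sigma$. By Theorem \ref{thm:glue},
\begin{equation}\label{eq:cocycle}
\rho_0(G,G'')=\kappa^{m(G,G',G'')}\rho_0(G,G')\,\rho_0(G',G'').
\end{equation}
Hence $\rho(W)=\rho_0(G_0,G)^{-1}\rho_0(G_0,G')$. So $\rho$ is a representation, and the product of the $\rho(W_i)$ telescopes to $\nabla(\Cyl(f))$.

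Since $f_{f(G)}=f\circ f_G$, the map $f\times\mathrm{id}$ is a diffeomorphism of cobordisms from $I(G,G')$ to $I(f(G),f(G'))$. By Theorem \ref{thm:inv}, $\rho_0$ is equivariant. The last formula is Theorem \ref{thm:glue} applied twice.
\end{proof}

Taking $M_\pm$ to be handlebodies gives a formula for the universal invariant of every closed $3$-manifold. Suppose that $M_-\cdot M_+$ is an integral homology sphere and that $f$ lies in the Torelli group. Then the left-hand side is the LMO invariant and $m$ does not depend on $f$, which is the situation of \cite[Theorem 5.4]{ABMP}.

\subsection{The anomaly}
The representation $\rho$ is multiplicative, and it is equivariant up to powers of $\kappa$. The map $\rho_0$ is equivariant, and it is multiplicative up to powers of $\kappa$. One cannot have both. The obstruction is the link between the Casson invariant and the signature cocycle found by Morita \cite{Mo}.

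\begin{proposition}\label{prop:anomaly}
For $g\geq3$, there is no $MC$-equivariant representation of $\Pt(\Sigma)$ in the elements of $\A_\Sigma$ with constant term $1$ whose value on $G_0\to f(G_0)$ is $\nabla(\Cyl(f))$ for all $f$ in the Torelli group.
\end{proposition}

\begin{proof}
Put $r(f)=\nabla(\Cyl(f))$ and $m(f,f')=m(\Cyl(f),\Cyl(f'))$. By \eqref{eq:cocycle},
\[
r(ff')=\kappa^{m(f,f')}\,r(f)\,f_*r(f').
\]
So the degree one part $r_1$ is a cocycle with values in $\Lambda^3H_1(\Sigma)$. The degree two part of the identity gives
\[
[r_1\cup r_1]=[m]\,\theta/16
\]
in the second cohomology of $MC$ with coefficients in the degree two part of $\A_\Sigma$. That module is semisimple, and $\theta$ is a nonzero invariant vector in it. Up to sign, $[m]$ is Meyer's signature class, which is rationally nonzero for $g\geq3$; see \cite{GM}. Hence $[r_1\cup r_1]\neq0$.

An equivariant representation would give a map $r'$ satisfying the same identity without $\kappa$, so that $[r'_1\cup r'_1]=0$. The cocycle $r'_1-r_1$ would vanish on the Torelli group, and so it would descend to $Sp(2g,\Z)$. There it is a coboundary, because the central element $-1$ acts by $-1$. Thus $[r'_1]=[r_1]$, a contradiction.
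\end{proof}

\section{Concluding remarks and questions}

\subsection{Self-gluing}
Theorem \ref{thm:glue} concerns gluing along one connected surface. It has no literal analogue when the top of a cobordism is glued to its own bottom. Indeed, $\nabla(\Sigma_1\times I)=1$, and closing up this cylinder gives the $3$-torus. The $3$-torus is obtained from $\#^3(S^1\times S^2)$ by surgery along one Y-graph, so by \eqref{eq:lead} its invariant has a nonzero term of degree one. By universality, self-gluing is still computed by a linear map between diagram spaces, but this map is not the one induced by inclusion.

\subsection{What remains open}
All our results are rational, and they say nothing about torsion in the graded quotients. The proof of Theorem \ref{thm:nosep} depends on a non-separating sphere, so it does not decide whether $\bigcap_k\F_k$ vanishes for homology cylinders. The space $\A(M)$ sees only the homology classes of the colors, and the refinement by homotopy classes proposed in \cite[\S6]{ABMP} is not addressed here. Finally, each of the finitely many constants $\rho_0(G,G')$ is given by \eqref{eq:def}, but we have no expression for it that is local at the edge of the Whitehead move.

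\end{document}
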